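# A complexity trichotomy for hard-constraint point processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complexity of approximating the partition function of hard-constraint point processes at high fugacity. Such a process consists of finitely many particle types in $\mathbb R^d$, with a minimum distance $R(i,j)$ between types $i$ and $j$. The input gives a region for each type.

The classification depends on whether the interacting pairs of types can be oriented so that $R$ satisfies the reverse triangle inequality. If they can, the problem reduces to #BIS at every fugacity. It is then #BIS-equivalent at high fugacity when $d\ge3$ and $R\ne0$. If they cannot, it is NP-hard at high fugacity in every dimension $d\ge2$.

In particular, approximating the hard-sphere partition function is NP-hard in every dimension $d\ge2$. For disks of unit diameter this holds at every fugacity $\lambda\ge5000$, which is far below the freezing point seen in simulations. The Widom–Rowlinson model is #BIS-equivalent with two types in dimension $d\ge3$, and NP-hard with three or more types.

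## 1 Introduction

For the discrete hard-core model, the limits of efficient approximation are well understood. On bounded-degree graphs the partition function can be approximated below the tree uniqueness threshold [Wei06], and this becomes NP-hard above it [Sly10].

For continuous models, research has concentrated on algorithms. Friedrich, Göbel, Katzmann, Krejca and Pappik [FGK+21] introduced hard-constraint point processes as a common framework for the hard-sphere and Widom–Rowlinson models. They obtained algorithms at low fugacity by discretization, and asked how far the fugacity bounds can be improved. Later algorithms handle arbitrary bounded activity functions, and hence arbitrary regions [MP22, AGPP23]. The largest regime we know for hard spheres is due to Göbel, Jenssen, Michelen, Pappik, Perkins and Schiller [GJM+26]. We know of no hardness result for these continuous models at a fixed fugacity.

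This article provides such results. The main contributions are the following.

- We classify all hard-constraint point processes in dimension $d\ge3$ at high fugacity as trivial, #BIS-equivalent or NP-hard. The NP-hardness also holds in the plane.
- We prove NP-hardness for identical hard spheres above an explicit fugacity.
- We show that the order of our inapproximability bound is essentially optimal.

### 1.1 Hard-constraint point processes

Fix a dimension $d$, a number of types $q$, a symmetric matrix $R\in\mathbb Q_{\ge0}^{q\times q}$ and rational fugacities $\lambda_1,\dots,\lambda_q>0$. For bounded regions $V=(V_1,\dots,V_q)$ in $\mathbb R^d$, the partition function is

$$Z(V)=\sum_{k\ge0}\frac1{k!}\sum_{\tau\colon[k]\to[q]}\ \prod_{s}\lambda_{\tau(s)}\int_{V_{\tau(1)}\times\dots\times V_{\tau(k)}}\ \prod_{s<t}\mathbf 1\{|x_s-x_t|\ge R(\tau(s),\tau(t))\}\,dx .$$

The normalized integrand is the Gibbs distribution. We write $\nu$ for Lebesgue measure and $|V|=\sum_i\nu(V_i)$. In [FGK+21] all types share one region. We let the region depend on the type, which makes no difference when $q=1$.

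A *box region* is a finite union of axis-parallel boxes with rational corners. The input to our problem consists of box regions $V_i\subseteq[0,\ell)^d$, with $\ell$ written in unary. The parameters $d$, $R$ and $\lambda$ are constants.

**Hard-sphere model.** Here $q=1$ and $R(1,1)=2r$.

**Widom–Rowlinson model.** Here $R(i,i)=0$, and $R(i,j)=r_i+r_j$ for $i\neq j$, with all radii positive.

### 1.2 The classification

**Definition 1.** The matrix $R$ is *superadditive* if its diagonal is zero and the pairs $\{i,j\}$ with $R(i,j)>0$ can be oriented so that
$$i\to j\to k\quad\text{implies}\quad R(i,k)\ge R(i,j)+R(j,k).$$

Every matrix whose positive entries form a bipartite graph is superadditive. So is a matrix on three types with zero diagonal and $R(1,3)\ge R(1,2)+R(2,3)$. Thus the criterion depends on the distances, and not only on which types interact.

Recall that #BIS is the problem of approximately counting independent sets in bipartite graphs [DGGJ04].

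**Theorem 2.** *For every $d\ge2$ and every $R$ there is a constant $\lambda_0$ such that the following holds.*

1. *If $R=0$, then $Z(V)=\exp\big(\sum_i\lambda_i\nu(V_i)\big)$.*
2. *If $R\neq0$ is superadditive, then approximating $Z(V)$ reduces to #BIS for all fugacities. If also $d\ge3$ and all $\lambda_i\ge\lambda_0$, then the problem is #BIS-equivalent.*
3. *If $R$ is not superadditive and all $\lambda_i\ge\lambda_0$, then for every $\delta>0$ it is NP-hard to approximate $\ln Z(V)$ within additive error $|V|^{1-\delta}$. Moreover, the Gibbs distribution has no polynomial-time approximate sampler unless $\mathrm{NP}=\mathrm{RP}$.*

For hard spheres the constant is explicit. Let $v_d$ be the volume of a ball of diameter $1/4$ in $\mathbb R^{d-2}$, so that $v_2=1$ and $v_3=1/4$.

**Theorem 3.** *Let $d\ge2$ and $\lambda(2r)^d\ge5000/v_d$. Then the conclusions of Theorem 2(3) hold for the hard-sphere model. The NP-hardness persists for connected regions.*

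The algorithms of [GJM+26] work for $\lambda(2r)^d$ up to about $2.4$ in the plane and $2.7$ in three dimensions. Hard spheres on general regions therefore pass from tractable to intractable as the fugacity grows. As $d\to\infty$, both their bound and ours have the form $e^{\Theta(d)}/\nu(B_{2r})$, where $B_{2r}$ is a ball of radius $2r$.

Our bound on $\ln(\lambda(2r)^d)$ is below $8.6$ for $d=2$ and below $10$ for $d=3$. Simulations of freezing correspond to values of about $13$ and $16$ (see [BK11, FS02]). So, according to these numerical estimates, hardness sets in while the homogeneous system is still a fluid.

The Widom–Rowlinson matrix satisfies the strict triangle inequality, and every orientation of a triangle contains a path $i\to j\to k$. This gives the following consequence of Theorem 2.

**Corollary 4.** *At sufficiently high fugacities, the Widom–Rowlinson model with type-dependent regions is #BIS-equivalent for $q=2$ and $d\ge3$. It is NP-hard for $q\ge3$ and $d\ge2$.*

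The error term in Theorem 2(3) cannot be made linear in the volume.

**Proposition 5.** *For all fixed $d,R,\lambda$ and $\varepsilon>0$, one can approximate $\ln Z(V)$ within additive error $\varepsilon|V|$ in polynomial time.*

### 1.3 Reduction from a discrete hard-core model

Our hardness proofs run discretization backwards. A union of small, well-placed cells has exactly the partition function of a hard-core model. We arrange the cells so that this model is the Ising model on a square, at a fixed low temperature. A large square then acts as a single spin, and well-separated boundary sites act as independent noisy copies of it. Paths of cells between squares couple these spins ferromagnetically if their length is even, and antiferromagnetically if it is odd. We can build odd paths whenever $R$ is not superadditive.

When $R$ is superadditive, the discretized conflict graph is a comparability graph. Its hard-core model then reduces exactly to a bipartite one.

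Several ingredients come from earlier work.

- Gadgets with two phases and nearly independent terminals are due to Sly [Sly10].
- Goldberg, Jerrum and McQuillan [GJM15] used such gadgets to prove hardness for planar graphs at constant activity; see also [GZ26]. Their graphs need not be conflict graphs of disks. The zero-temperature ancestor of these results is [Bar82].
- Summing out subdividing vertices is the decoration transformation [Fis59].
- Lemma 6 is a metric version of Gallai's forcing relation [Gal67].
- Lemma 8 uses Fulkerson's splitting of a partial order [Ful56]. The unweighted relation between antichains and #BIS is in [DGGJ04].

The closest discrete analogue of Theorem 2 is the trichotomy for list $H$-colourings [GGJ17].

### 1.4 Discussion and future directions

Our results leave the two deepest questions in this area untouched. They do not prove a phase transition for homogeneous hard spheres in $\mathbb R^d$, and they do not determine the complexity of #BIS. The best algorithm we know for #BIS runs in time $\exp(\tilde O(n^{1/3}))$ [LY26].

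We also prove nothing for the cubes $[0,\ell)^d$ on which [FGK+21] state their algorithms. For cubes, NP-hardness would imply $\mathrm{NP}\subseteq\mathrm{P/poly}$. Indeed, by (1) below, a table of polynomially many values answers all queries of a given size and accuracy. Convex regions are a natural intermediate case.

Three further questions remain open: the exact computational threshold for hard spheres, the superadditive case in the plane, and the classification when all types share one region.

## 2 Preliminaries

Adding a set $U$ to $V_i$ can only increase the partition function, and dropping all constraints on the new particles bounds the increase:

$$1\le Z(V_1,\dots,V_i\cup U,\dots,V_q)/Z(V)\le e^{\lambda_i\nu(U)}.\tag{1}$$

Scaling the regions and $R$ by $c$, and the fugacities by $c^{-d}$, leaves $Z$ unchanged. We write $R_{\max}$ for the largest entry of $R$.

For a graph $G$ with activities $a$, let $Z_{\rm HC}(G,a)=\sum_I\prod_{v\in I}a_v$, where $I$ ranges over independent sets. For bipartite $G$, approximating $Z_{\rm HC}(G,a)$ reduces to #BIS. To see this, complement one side and replace the constraints by strong couplings. The result is a ferromagnetic Ising model with local fields, which reduces to #BIS [GJ07].

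We use three more standard results.

- Maximum independent set is NP-hard on planar graphs of maximum degree three [GJ77].
- A subdivision of such a graph can be embedded in a polynomial-size square grid in polynomial time [Val81].
- The zero-field Ising partition function of a planar graph with rational edge weights can be computed exactly in polynomial time [Fis66].

**The random-cluster model.** Our Ising model has spins in $\{0,1\}$ and edge weights

$$W_0=\begin{pmatrix}16&4\\4&16\end{pmatrix}.$$

It is obtained by sampling the random-cluster model with edge parameter $3/4$ and cluster weight $2$, and giving each open cluster a uniform spin. We use the domain Markov property and monotonicity in boundary conditions [Gri06, Chapters 3 and 4].

Given all other edges, an edge is open with probability at least $3/5$, under any boundary condition. So the open edges dominate Bernoulli percolation with parameter $3/5$, and the closed edges are dominated by percolation with parameter $2/5$. The critical value on $\mathbb Z^2$ and on the half-plane is $1/2$, and subcritical connection probabilities decay exponentially [Gri99]. Call a path in the dual lattice a *barrier* if it crosses only closed edges of the graph under consideration. Then there are absolute constants $C,c,m_0>0$ with the following properties.

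- **(P1)** A given face starts a barrier of diameter at least $s$ with probability at most $Ce^{-cs}$.
- **(P2)** In Bernoulli percolation with parameter $3/5$ on the half-plane, a boundary vertex lies in an infinite cluster with probability at least $m_0$.

Distances and diameters in $\mathbb Z^2$ refer to the maximum norm.

## 3 Superadditive interactions

Call a closed walk $i_0,i_1,\dots,i_k=i_0$ of types *taut* if, with indices taken modulo $k$, every $s$ satisfies

$$R(i_s,i_{s+1})>0\quad\text{and}\quad R(i_{s-1},i_{s+1})<R(i_{s-1},i_s)+R(i_s,i_{s+1}).$$

**Lemma 6.** *Suppose $R$ has zero diagonal. If $R$ is not superadditive, it has a taut closed walk of odd length. If $R$ is superadditive, every orientation as in Definition 1 is transitive.*

*Proof.* Form a digraph on the ordered pairs $(i,j)$ with $R(i,j)>0$. It has an arc from $(i,j)$ to $(j,k)$ whenever $R(i,k)<R(i,j)+R(j,k)$. Its closed walks are exactly the taut closed walks.

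There is always an arc from $(i,j)$ to $(j,i)$. Hence an arc from $(i,j)$ to $(j,k)$ can be undone in three steps, along $(j,k),(k,j),(j,i),(i,j)$. It follows that if there is no odd closed directed walk, then the underlying undirected graph is bipartite.

In that case, orient $i\to j$ when $(i,j)$ lies in the first class. Exactly one of $(i,j)$ and $(j,i)$ does. If $i\to j\to k$, then no arc joins $(i,j)$ to $(j,k)$, so $R(i,k)\ge R(i,j)+R(j,k)$. Thus $R$ is superadditive.

For the second claim, let $i\to j\to k$. Then $R(i,k)>R(i,j)>0$, so the pair $\{i,k\}$ is oriented. If $k\to i$, then $j\to k\to i$ gives $R(i,j)>R(i,k)$, a contradiction. ∎

We use a variant of the discretization in [FGK+21]. For an integer $N$, the graph $G_N$ has a vertex $(x,i)$ for each $x\in N^{-1}\mathbb Z^d$ and each type $i$ such that
$$u=\nu\big(V_i\cap(x+[0,1/N)^d)\big)>0.$$
Its activity is $\lambda_iu$ if $R(i,i)>0$, and $e^{\lambda_iu}-1$ otherwise. Distinct vertices $(x,i)$ and $(y,j)$ are adjacent if $|x-y|<R(i,j)$.

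**Lemma 7.** *There is a constant $C_0=C_0(d,R,\lambda)$ such that, whenever $N\ge C_0(1+|V|)$,*
$$|\ln Z_{\rm HC}(G_N,a)-\ln Z(V)|\le C_0|V|/N.$$

*Proof.* The quantity $Z_{\rm HC}(G_N,a)$ is the partition function of the process that tests distances after rounding every particle down to the grid. Rounding changes distances by at most $\theta=2\sqrt d/N$. Let $Z^\pm$ be the partition functions obtained by adding $\pm\theta$ to every positive entry of $R$. Both quantities in the lemma lie in $[Z^+,Z^-]$.

The ratio $Z^+/Z^-$ is the probability, under the less constrained process, that no two particles of interacting types $i,j$ have distance in $[R(i,j)-\theta,R(i,j)+\theta)$. Deleting two particles preserves validity, so the pair density of types $i,j$ is at most $\lambda_i\lambda_j$. The expected number of offending pairs is therefore $O(\theta|V|)$. Markov's inequality gives $Z^+/Z^-\ge1-O(\theta|V|)$, and the claim follows. ∎

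**Lemma 8.** *Let $G$ be transitively oriented. Let $G^\pm$ be the bipartite graph with two copies $v^-,v^+$ of each vertex $v$, both of activity $a_v$, and an edge $u^-v^+$ for each arc $u\to v$. Then*
$$Z_{\rm HC}(G^\pm,a)=Z_{\rm HC}(G,a)\prod_v(1+a_v).$$

*Proof.* Split one vertex $v$ at a time, giving its incoming arcs to $v^+$ and its outgoing arcs to $v^-$. This preserves transitivity.

Fix an independent set $I$ of the other vertices. Let $A$ indicate that $I$ contains no in-neighbour of $v$, and let $B$ indicate that it contains no out-neighbour. Every in-neighbour is adjacent to every out-neighbour, so $A+B\ge1$. Hence
$$(1+a_vA)(1+a_vB)=(1+a_v)(1+a_vAB).$$
Summing over $I$ shows that the split multiplies the partition function by $1+a_v$. ∎

*Proof of the reduction to #BIS in Theorem 2(2).* Orient each edge of $G_N$ according to the types of its endpoints. If $(x,i)\to(y,j)\to(z,k)$, then $i\to k$ by Lemma 6, and
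$$|x-z|<R(i,j)+R(j,k)\le R(i,k).$$
So the orientation is transitive. To obtain relative error $\varepsilon$, apply Lemma 7 with $N=O((1+|V|)/\varepsilon)$, and then Lemma 8. ∎

*Proof of Proposition 5.* We use the shifting argument of [Bak94], as [GJM15] do for planar graphs. Assume $R\ne0$. For an integer $K$ and $0\le s<K$, delete all points that have some coordinate in $[sR_{\max},(s+1)R_{\max})$ modulo $KR_{\max}$. For some $s$ the deleted volume is at most $d|V|/K$. By (1), this changes $\ln Z$ by $O(|V|/K)$.

What remains splits into non-interacting pieces, each inside a cube of side $KR_{\max}$. Apply Lemma 7 to every piece with a large constant $N$, and evaluate the resulting constant-size models by enumeration. The total error is $O(|V|/K+|V|/N)$. ∎

## 4 Realizing hard-core models by cells

A *cell* is a box region together with a type. A finite family of cells is *admissible* if it has the following three properties.

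- Cells of the same type are disjoint.
- A cell of type $i$ with $R(i,i)>0$ has diameter less than $R(i,i)$.
- For two distinct cells of types $i$ and $j$, either all distances between them are less than $R(i,j)$, or none is. In the first case the cells are *adjacent*.

Let $V_i$ be the union of the cells of type $i$. Grouping configurations by their set of non-empty cells gives

$$Z(V)=Z_{\rm HC}(G,a),\tag{2}$$

where $G$ is the adjacency graph. A cell $U$ of type $i$ has activity $\lambda_i\nu(U)$ if $R(i,i)>0$, and $e^{\lambda_i\nu(U)}-1$ otherwise.

Shortening one side of a cell keeps the family admissible, and lowers the activity to any desired value up to an exponentially small error. All activities that we use lie in $[1,256]$. So this error is negligible, and we ignore it.

### 4.1 The Ising model on the square lattice

Fix types $i_0,i_1$ and scale so that $R(i_0,i_1)=1$. We assume that either $i_0=i_1$, or $R(i_0,i_0)=R(i_1,i_1)=0$. Fix a box region $T\subset\mathbb R^{d-2}$ of diameter at most $1/4$, with the origin in its interior. For $d=2$ it is a point of measure one. Assume
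$$\lambda_{i_0}\nu(T)\ge4500\quad\text{and}\quad\lambda_{i_1}\nu(T)\ge4500.\tag{3}$$

Embed $\mathbb Z^2$ in the first two coordinates with spacing $1.54$. A lattice vertex gets the *vertex cell* $(\text{centred square of side }0.3)\times T$, of type $i_0$. The midpoint of a lattice edge gets the *edge cell* $(\text{centred square of side }0.06)\times T$, of type $i_1$.

**Lemma 9.** *For a finite subgraph $F$ of $\mathbb Z^2$, the cells of its vertices and edges are admissible. The only adjacencies join a vertex cell to an incident edge cell. Vertex cells can have any activity up to $256$, and edge cells any activity up to $15$.*

*Proof.* Every cell has diameter less than one. Points of a vertex cell and of an incident edge cell have squared distance at most
$$0.95^2+0.18^2+0.25^2=0.9974<1.$$
The cells of two perpendicular edges with a common endpoint have distance at least $0.71\sqrt2>1$. For all other pairs, the centres differ by at least $1.54$ in some coordinate, so the distance is at least $1.24$.

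By (3), the available activities are at least $0.09\cdot4500=405$ and $0.0036\cdot4500=16.2$. ∎

Give each edge cell activity $15$, and the cell of a vertex $x$ activity $4^{\deg_F(x)}$. Let $\sigma_x$ indicate that the cell of $x$ is occupied. Summing out the cell of an edge $xy$ gives $16$ if $\sigma_x=\sigma_y=0$, and $1$ otherwise. Now assign one factor $4$ from each occupied endpoint to the edge. Its weight becomes $W_0(\sigma_x,\sigma_y)$. Thus these cells realize our Ising model on $F$ exactly.

### 4.2 Links

A *link of span $g$* is a path of cells that joins the vertex cells of $x$ and $x+ge_1$, and runs along the segment between them. Apart from its two end adjacencies, it must be non-adjacent to all lattice cells in the half-planes $\{y_1\le x_1\}$ and $\{y_1\ge x_1+g\}$. Vertical links are defined in the same way.

The *even link* is the lattice path with $g$ edges, with activities as above. It contributes the weight matrix $W_0^g$, which has positive determinant and equal diagonal entries.

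An *odd link* has an odd number of edges, hence an even number $k\ge2$ of inner cells, each of activity one. It contributes the matrix
$$\begin{pmatrix}F_{k+2}&F_{k+1}\\F_{k+1}&F_k\end{pmatrix}$$
of Fibonacci numbers, which has determinant $-1$.

**Lemma 10.** *If $i_0=i_1$, then (3) suffices for an odd link of span $2$. If $R$ has zero diagonal and $i_0,i_1,\dots,i_k=i_0$ is a taut closed walk of odd length, then there is an odd link of some span $g\ge2$ for all sufficiently large fugacities.*

*Proof.* We measure positions along the segment, starting from the centre of the first vertex cell. The cells of the left half-plane end at position $0.15$, and symmetrically on the right.

Suppose first that $i_0=i_1$. Use four cells $(\text{square of side }0.02)\times T$, centred at $0.77$, $1.28$, $1.80$ and $2.31$. The outer two lie inside ordinary edge cells, so they have the required adjacencies by Lemma 9. The inner two have distance at least $1.12$ from both half-planes. Consecutive cells are adjacent, and the others have distance at least $1.01$. The available activity is at least $0.0004\cdot4500>1$.

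Now consider the second case. Choose a rational $\epsilon\in(0,0.1]$ such that, for all $s$, the number
$$(1-\epsilon)\big(R(i_{s-1},i_s)+R(i_s,i_{s+1})\big)$$
exceeds each of $R(i_{s-1},i_s)$, $R(i_s,i_{s+1})$ and $R(i_{s-1},i_{s+1})$. This is possible because the walk is taut.

We place typed points on the line in $k+1$ consecutive stretches. For $0\le s<k$, stretch $s$ alternates between types $i_s$ and $i_{s+1}$, with an odd number of steps of length $(1-\epsilon)R(i_s,i_{s+1})$. The last stretch alternates between $i_0$ and $i_1$, with an even number of steps of length $1-\epsilon$. The total number of steps is odd, and both ends have type $i_0$. Make every stretch much longer than $R_{\max}$.

We make two adjustments, both at distance more than $R_{\max}+1$ from all junctions between stretches. The first and last steps get length $0.77$. Ten steps in the middle of the last stretch are shortened to rational lengths of at least $0.6$, so that the total length becomes $1.54g$ for an integer $g$.

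Consecutive points conflict. No other pair does, for the following reasons.

- Within a stretch, equal types do not interact. Non-consecutive points of different types are at least three steps apart, which exceeds their range.
- Points on opposite sides of a junction are out of range by the choice of $\epsilon$.
- Points in non-consecutive stretches are more than $R_{\max}$ apart.

Only the types $i_0$ and $i_1$ occur within distance $R_{\max}+1$ of the ends. The two outermost inner points are centres of ordinary edge cells. All other inner points are at distance more than one from both half-planes.

All these inequalities are strict. So we may replace the inner points by small cubes of a fixed size. These have activity at least one when the fugacities are large. ∎

## 5 Squares as spins

Consider the Ising model on $\Lambda=\{1,\dots,L\}^2$ with free boundary. A set of *$w$-ports* is a set of boundary vertices whose distances from one another, and from the corners, exceed $6w$.

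**Lemma 11.** *There are absolute constants $C,c>0$, and for each $w\ge4$ a number $m\in[m_0,1]$, with the following property. For all $L>6w$ and all $w$-ports $x_1,\dots,x_k$, the law of $(\sigma_{x_1},\dots,\sigma_{x_k})$ is within total variation distance $\eta=CL^3e^{-cw}$ of the following law. Choose a uniform bit $S$, and let each port independently equal $S$ with probability $(1+m)/2$.*

*Proof.* Let $D=[-3w,3w]\times[0,3w]$, and call its vertices of norm $3w$ the *rim*. Let $A$ be the event that the origin is joined by an open path to a vertex of norm $w$. Define $m$ as the probability of $A$ in the random-cluster model on $D$ with wired rim. By (P2), $m\ge m_0$.

*Step 1: the rim has little influence.* Consider any wiring of the rim. By monotonicity, $A$ has probability at most $m$.

Call an open path in $\{w<\|x\|_\infty<3w\}$ an *arch* if it joins the left part of the bottom side to the right part. If there is no arch, then by planar duality a barrier of diameter at least $w$ crosses this half-annulus. By (P1), this has probability $O(w^2e^{-cw})$.

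Condition on the outermost arch, which is determined by the edges on and outside it. The edges inside follow the random-cluster model with the arch wired. This dominates the restriction of the model on $D$ with wired rim. Hence $A$ has probability at least $m-O(w^2e^{-cw})$.

Each port $x_j$ has its own copy of $D$ inside $\Lambda$, and these copies are disjoint. Let $A_j$ be the corresponding copy of $A$. We reveal the events one at a time and use the domain Markov property. This shows that their indicators are within distance $O(kw^2e^{-cw})$ of independent Bernoulli$(m)$ variables.

*Step 2: there is only one large cluster.* Suppose that $A_i$ and $A_j$ hold, but the open clusters $C_i$ and $C_j$ of the two ports differ. Let $U$ be the component of $\Lambda\setminus C_i$ containing $C_j$. Both $U$ and $\Lambda\setminus U$ are connected and have diameter at least $w$.

The edges between these two sets are closed and form a minimal cut. Their duals therefore form a cycle, or a path with both ends outside $\Lambda$. If this barrier had diameter less than $w/2$, the cut would lie in a box of diameter less than $w$. The complement of that box in $\Lambda$ is connected. One side of the cut would then lie inside the box, which is impossible.

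By (P1), except with probability $O(L^2e^{-cw/2})$, all ports $x_j$ for which $A_j$ holds lie in one cluster. Every other port lies in its own cluster, inside its copy of $D$.

*Step 3: colouring.* Let $S$ be the spin of the common cluster, or a fresh bit if no $A_j$ holds. A port copies $S$ if $A_j$ holds, and has an independent uniform spin otherwise. Together with Step 1, this proves the lemma after adjusting the constants. ∎

We can compute $m$ to within $O(\eta)$ in time polynomial in $L$. Two ports agree with probability $(1+m^2)/2\pm\eta$. This probability can be computed exactly by adding an edge between them in the outer face and applying [Fis66].

## 6 Hardness

### 6.1 Layouts

A *layout* of a graph $H$ is a graph $Q$ in which every node $u$ has a position $p_u\in\mathbb Z^2$ and a height $z_u$, subject to three conditions.

1. The nodes are partitioned into connected sets $Q_v$, one for each $v\in V(H)$. Two of these sets are joined by exactly one edge if the corresponding vertices are adjacent in $H$, and by none otherwise. Such edges are *external*, and all others are *internal*.
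2. Adjacent nodes occupy neighbouring lattice positions, and their heights differ by at most $1/8$. No two edges occupy the same pair of positions.
3. If two nodes share a position, their heights are $0$ and $2$, and each has the same height as all its neighbours.

The layout is *flat* if all heights are zero. Planar graphs of maximum degree three have flat layouts of polynomial size by [Val81].

Every bipartite graph also has a layout of polynomial size. Represent left vertex $i$ by a path along row $20i$ at height $0$. Represent right vertex $j$ by a path along column $20j$ at height $2$. For an edge $ij$, add a path from $(20j+8,20i)$ through $(20j+8,20i+8)$ to $(20j,20i+8)$. It rises by $1/8$ in each of its 16 steps, and its inner nodes belong to the set of $i$.

### 6.2 Simulating a hard-core model

**Proposition 12.** *Assume (3), and let a graph $H$ with a layout $Q$, an integer $t\ge0$ and $\varepsilon\in(0,1]$ be given. Suppose that one of the following holds.*

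- *(a) An odd link exists and $Q$ is flat.*
- *(b) The graph $H$ is bipartite, $t=0$, $d\ge3$, and $T$ has diameter at most $1/8$.*

*Then, in time polynomial in $|Q|$, $t$ and $1/\varepsilon$, one can compute an instance $V$ and a number $c_*$ such that*
$$|\ln Z(V)-c_*-\ln Z_{\rm HC}(H,2^t)|\le\varepsilon.$$

*Proof.* Let $n$ be the number of nodes of $Q$. Let $g$ be the span of the odd link in case (a), and let $g=2$ in case (b). The parameters $M,M',w,L$ are chosen below.

*The instance.* For each node $u$, take the Ising cells of the square $(L+g-1)p_u+\{1,\dots,L\}^2$. Translate them by $z_u$ in the third coordinate, if $z_u\ne0$. Facing sides of neighbouring squares are then $g$ lattice steps apart.

For each edge of $Q$, join the two facing sides by $M$ parallel links, placed at the height of one endpoint. We use odd links for external edges in case (a), and even links everywhere else. In each square, also choose $M'$ further boundary vertices, and multiply their activities by a number $f_u\in[1/4,4]$.

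Let $K=M|E(Q)|+M'n$ be the total number of links and modified vertices. With $L=7w(2K+1)$, we can place all link ends and modified vertices at distinct $w$-ports. We take $w>R_{\max}$, so that different links do not interact.

A port has degree three in its square, so no activity exceeds $256$. In case (b), a height difference of $1/8$ and the diameter of $T$ together stay within the allowance $1/4$ of Lemma 9. Squares that share a position, and their links, are separated in height by more than one. Hence the family is admissible and has exactly the intended adjacencies.

By (2),
$$Z(V)=Z_\square^{\,n}\,\mathbb E[\Phi].$$
Here $Z_\square$ is the Ising partition function of one square, and the expectation is over independent Ising configurations in the squares. The function $\Phi$ is a product of $K$ factors: an entry of a link matrix for each link, and $f_u^{\sigma_x}$ for each modified vertex $x$. The ratio between the largest and smallest value of any factor is at most a constant $B$.

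*The effective model.* Put
$$P=\frac12\begin{pmatrix}1+m&1-m\\1-m&1+m\end{pmatrix}.$$
For a link matrix $W$, let $\overline W=PWP$. Let $\bar f_u(s)=P(s,0)+P(s,1)f_u$.

Replace the law of the ports in every square by the law from Lemma 11. This changes $\mathbb E[\Phi]$ by at most $n\eta\max\Phi\le n\eta B^K\min\Phi$. Each port occurs in only one factor, so

$$\mathbb E[\Phi]=(1\pm n\eta B^K)\;2^{-n}\sum_{S\in\{0,1\}^{V(Q)}}\ \prod_{e=uu'}\overline W_e(S_u,S_{u'})^M\ \prod_u\bar f_u(S_u)^{M'}.\tag{4}$$

Write
$$\ln\overline W(s,s')=\alpha+\gamma(s+s')+\beta ss'.$$
Since $\det\overline W=m^2\det W$, we have $\beta>0$ for the even link and $\beta<0$ for the odd link. For the even link, the diagonal entries are equal, so
$$\ln\overline W(s,s')=\alpha-\tfrac\beta2(s-s')^2.$$

Because $m\ge m_0$, there is a constant $b>0$, independent of $w$, with two properties. First, both links satisfy $b\le|\beta|\le1/b$ and $|\gamma|\le1/b$. Second, $\ln(\bar f_u(1)/\bar f_u(0))$ takes every value in $[-b,b]$ as $f_u$ ranges over $[1/4,4]$.

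*Choosing the fields.* Set
$$M=\Big\lceil\tfrac2b\big(n+tn+\ln(4/\varepsilon)\big)\Big\rceil,\qquad M'=\Big\lceil\tfrac1b\big(t+8M/b\big)\Big\rceil.$$
By choosing $f_u$, we can add any term $h_uS_u$ with $|h_u|\le t+8M/b$ to the logarithm of the summand in (4). Since $Q$ has maximum degree four, this is enough to adjust all linear terms as follows. Up to an additive constant, we make that logarithm equal to

$$t\ln2\sum_{v\in V(H)}S_{u(v)}\;-\;M\sum_{uu'\text{ internal}}\frac{\beta_e}2(S_u-S_{u'})^2\;-\;M\sum_{uu'\text{ external}}|\beta_e|\,\pi(S_u,S_{u'}).\tag{5}$$

Here $u(v)$ is a fixed node of $Q_v$, and $\beta_e$ belongs to the links of the edge $e=uu'$. In case (a), $\pi(s,s')=ss'$. In case (b), $\pi(s,s')=s(1-s')$, where $u$ is the endpoint on the left side of $H$.

The last two sums in (5) vanish exactly when $S$ is constant on every $Q_v$ and encodes an independent set of $H$. In case (b), the right side is encoded by its complement. These assignments have total weight $Z_{\rm HC}(H,2^t)\ge1$. All other assignments together have weight at most
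$$2^n\,2^{tn}e^{-Mb/2}\le\varepsilon/4.$$

*Precision.* The numbers $M$, $M'$ and $K$ do not depend on $w$. So we can take $w=C'(K+\ln(2/\varepsilon))$, with a constant $C'$ large enough that $n\eta B^K$ and $K\eta$ are as small a multiple of $\varepsilon$ as we wish. The instance has polynomial size.

We compute $Z_\square$ exactly, and $m$ to within $O(\eta)$. From this estimate we compute rational values $f_u$, and the additive constant omitted from (5). The logarithms of all factors in (4) are Lipschitz in $m$ and $f_u$. The resulting error is therefore $O(K\eta)$, uniformly in $S$. Collecting the constants gives $c_*$. ∎

### 6.3 Proofs of the main theorems

*Proof of Theorem 2.* Part 1 is immediate, and the reduction to #BIS in part 2 was proved in Section 3.

For the converse in part 2, choose types $i_0,i_1$ with $R(i_0,i_1)>0$, and give all other types empty regions. For large fugacities, (3) holds with a set $T$ of diameter at most $1/8$. Proposition 12(b) then turns an approximation of $Z(V)$ into an approximation of the number of independent sets of any bipartite graph.

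For part 3, suppose that $R$ is not superadditive. Either some $R(i,i)$ is positive, or Lemma 6 gives a taut closed walk of odd length. In both cases, Lemma 10 provides an odd link for large fugacities.

Let $H$ be a planar graph of maximum degree three, with $h$ vertices and independence number $\alpha(H)$. Apply Proposition 12(a) with $t=10h$ and $\varepsilon=1$. Since
$$10h\,\alpha(H)\le\log_2Z_{\rm HC}(H,2^t)\le10h\,\alpha(H)+h,$$
an estimate of $\ln Z(V)$ within additive error $2$ determines $\alpha(H)$.

Now take $k=\lceil(1+|V|)^{1/\delta}\rceil$ copies of $V$, at mutual distance more than $R_{\max}$. This multiplies both $\ln Z$ and the volume by $k$. An additive error of $(k|V|)^{1-\delta}$ on the new instance gives an error of at most one for $\ln Z(V)$. This proves NP-hardness.

Finally, suppose there is a polynomial-time approximate sampler. Divide the regions into polynomially many boxes of volume at most one, and remove them one at a time. Each ratio of consecutive partition functions is the probability that the removed box contains no particle of its type. By (1), this probability is bounded below by a constant. Sampling therefore estimates all the ratios, and hence $Z(V)$, in randomized polynomial time. This implies $\mathrm{NP}=\mathrm{RP}$. ∎

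*Proof of Theorem 3.* Scale so that $2r=1$. Let $T$ be a box region inside the ball of diameter $1/4$ about the origin, containing the origin in its interior, with $\nu(T)\ge0.9\,v_d$. Then $\lambda\nu(T)\ge4500$, so (3) holds. By Lemma 10, no further condition on $\lambda$ is needed for the odd link, and the preceding proof applies.

To make the region connected, join its cells by thin boxes of total volume at most $1/\lambda$. By (1), this changes $\ln Z$ by at most one, which the reduction tolerates. ∎

## References

- **[AGPP23]** K. Anand, A. Göbel, M. Pappik, W. Perkins. Perfect sampling for hard spheres from strong spatial mixing. arXiv:2305.02450.
- **[Bak94]** B. S. Baker. Approximation algorithms for NP-complete problems on planar graphs. *J. ACM* 41, 1994.
- **[Bar82]** F. Barahona. On the computational complexity of Ising spin glass models. *J. Phys. A* 15, 1982.
- **[BK11]** E. P. Bernard, W. Krauth. Two-step melting in two dimensions: first-order liquid-hexatic transition. *Phys. Rev. Lett.* 107, 2011.
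- **[DGGJ04]** M. Dyer, L. A. Goldberg, C. Greenhill, M. Jerrum. The relative complexity of approximate counting problems. *Algorithmica* 38, 2004.
- **[FGK+21]** T. Friedrich, A. Göbel, M. Katzmann, M. S. Krejca, M. Pappik. Algorithms for hard-constraint point processes via discretization. arXiv:2107.08848.
- **[Fis59]** M. E. Fisher. Transformations of Ising models. *Phys. Rev.* 113, 1959.
- **[Fis66]** M. E. Fisher. On the dimer solution of planar Ising models. *J. Math. Phys.* 7, 1966.
- **[FS02]** D. Frenkel, B. Smit. *Understanding Molecular Simulation*, 2nd ed. Academic Press, 2002.
- **[Ful56]** D. R. Fulkerson. Note on Dilworth's decomposition theorem for partially ordered sets. *Proc. AMS* 7, 1956.
- **[Gal67]** T. Gallai. Transitiv orientierbare Graphen. *Acta Math. Acad. Sci. Hungar.* 18, 1967.
- **[GGJ17]** A. Galanis, L. A. Goldberg, M. Jerrum. A complexity trichotomy for approximately counting list $H$-colorings. *ACM Trans. Comput. Theory* 9, 2017.
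- **[GJ77]** M. R. Garey, D. S. Johnson. The rectilinear Steiner tree problem is NP-complete. *SIAM J. Appl. Math.* 32, 1977.
- **[GJ07]** L. A. Goldberg, M. Jerrum. The complexity of ferromagnetic Ising with local fields. *Combin. Probab. Comput.* 16, 2007.
- **[GJM15]** L. A. Goldberg, M. Jerrum, C. McQuillan. Approximating the partition function of planar two-state spin systems. *J. Comput. Syst. Sci.* 81, 2015.
- **[GJM+26]** A. Göbel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller. Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps. arXiv:2606.28009.
- **[Gri99]** G. Grimmett. *Percolation*, 2nd ed. Springer, 1999.
- **[Gri06]** G. Grimmett. *The Random-Cluster Model*. Springer, 2006.
- **[GZ26]** H. Guo, X. Zhang. Approximating spin systems on planar graphs. arXiv:2608.06172.
- **[LY26]** J. Liu, Y. Yin. Approximating #BIS in $\exp(\tilde O(n^{1/3}))$ time. arXiv:2611.06657.
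- **[MP22]** M. Michelen, W. Perkins. Strong spatial mixing for repulsive point processes. arXiv:2202.08753.
- **[Sly10]** A. Sly. Computational transition at the uniqueness threshold. *FOCS*, 2010.
- **[Val81]** L. G. Valiant. Universality considerations in VLSI circuits. *IEEE Trans. Comput.* 30, 1981.
- **[Wei06]** D. Weitz. Counting independent sets up to the tree threshold. *STOC*, 2006.
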